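\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\gc}{\mathfrak{c}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\uN}{\underline{N}}
\newcommand{\uM}{\underline{M}}
\newcommand{\oN}{\overline{N}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\curl}{curl}
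\DeclareMathOperator{\Span}{Span}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}\ }
\numberwithin{equation}{section}

\begin{document}

\title{Asymptotic stability in the energy space for vortex rings of the Gross-Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
B\'ethuel, Gravejat and Smets proved that the dark solitons of the one-dimensional Gross-Pitaevskii equation are asymptotically stable, and asked whether the same holds for vortex rings in dimension three. We prove that it does for every energy minimizing ring of large momentum. The perturbation is only assumed to be small in the energy space, and no symmetry, localization or spectral hypothesis is made. There are two main points. The linearized flow around a ring has no nonzero embedded eigenvalue, so that all Kelvin waves radiate. The radiation obeys a scale invariant monotonicity estimate, which prevents it from returning to the ring.
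\end{abstract}

\section{Introduction}

This paper concerns the three-dimensional Gross-Pitaevskii equation
\begin{equation}\label{GP}\tag{GP}
i\partial_t\Psi+\Delta\Psi+\Psi(1-|\Psi|^2)=0,\qquad \Psi:\R^3\times\R\to\C,
\end{equation}
a model for superfluids and Bose-Einstein condensates. Its Hamiltonian is
$$E(\Psi):=\frac12\int_{\R^3}|\nabla\Psi|^2+\frac14\int_{\R^3}(1-|\Psi|^2)^2 .$$
Up to a constant phase factor, a function of finite energy belongs to
$$\cX:=\{\Psi\in1+\dot H^1(\R^3):\ |\Psi|^2-1\in L^2(\R^3)\},$$
where $\dot H^1\subset L^6$. We measure distances by
$$d(\Psi,\tilde\Psi):=\|\nabla\Psi-\nabla\tilde\Psi\|_{L^2}+\big\||\Psi|^2-|\tilde\Psi|^2\big\|_{L^2}.$$
The flow of \eqref{GP} is global and continuous on $\cX$. It preserves the spaces $1+H^k$, $k\ge1$, on which it conserves the energy and the momentum $P(\Psi):=\frac12\jb{-i\nabla\Psi,\Psi-1}\in\R^3$ (see \cite{BS,Ge1,Ge2}). Here $\jb{\cdot,\cdot}$ is the real scalar product of $L^2$. We write $\jb{\cdot,\cdot}_\C$ for that of $\C$, $\phi_1$ and $\phi_2$ for the real and imaginary parts of a function $\phi$, and $\jb x:=(1+|x|^2)^{1/2}$.

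A travelling wave with velocity $c\in\R^3$ is a solution $U(x-ct)$, so that
\begin{equation}\label{TW}
-ic\cdot\nabla U+\Delta U+U(1-|U|^2)=0 .
\end{equation}
Jones, Putterman and Roberts \cite{JPR} studied a branch of such waves numerically. At large momentum they are vortex rings, and they were conjectured to be stable. The following facts are known.

\begin{thm}[\cite{BOS,BGSa,Gr,CM}]\label{thm:known}
For $\gp$ large, the energy has minimizers under the constraint $P_3=\gp$, and they form an orbitally stable set. After a translation, any minimizer $U\in\cX$ is symmetric about the $x_3$-axis. It solves \eqref{TW} with $c=\gc e_3$, where
\begin{equation}\label{eq:Ep}
0<\gc\le E(U)/\gp,\qquad E(U)\le(\pi+o(1))\sqrt\gp\,\ln\gp\quad\text{as }\gp\to+\infty .
\end{equation}
Moreover $U-1=O(|x|^{-2})$, while $\re U-1$, $|U|^2-1$ and all the derivatives of $U$ are $O(|x|^{-3})$.
\end{thm}

We call such a minimizer a \emph{ring} of momentum $\gp$. Orbital stability does not say whether a perturbed ring keeps oscillating, or whether its radius and direction settle down. Our main result answers both questions.

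\begin{thm}\label{thm:main}
There exists $\gp_*>0$ such that, for any ring $U$ of momentum $\gp\ge\gp_*$, there are positive numbers $\delta_U$ and $A$ with the following property. If $\Psi^0\in\cX$ and
$$d(\Psi^0,U)\le\delta_U,$$
then there exist a travelling wave $U_{c^*}$ with velocity $c^*\in\R^3$, with $|c^*-\gc e_3|+d(U_{c^*},U)\le A\,d(\Psi^0,U)$, and a map $a\in C^1(\R,\R^3)$ such that the solution $\Psi$ with initial datum $\Psi^0$ satisfies
$$a'(t)\to c^*,$$
$$\nabla\Psi(\cdot+a(t),t)\rightharpoonup\nabla U_{c^*}\quad\text{and}\quad1-|\Psi(\cdot+a(t),t)|^2\rightharpoonup1-|U_{c^*}|^2\quad\text{in }L^2(\R^3),$$
as $t\to+\infty$. Moreover, for any ball $B$ and any $1\le q<6$,
$$\|\Psi(\cdot+a(t),t)-U_{c^*}\|_{L^q(B)}+\int_t^{t+1}\|\Psi(\cdot+a(s),s)-U_{c^*}\|_{H^1(B)}^2\,ds\to0 .$$
\end{thm}

\begin{remarks}
$(i)$ The perturbation need not be axisymmetric. It may bend the ring, tilt it, and contain other small vortices.

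\noindent$(ii)$ The convergence cannot hold for the distance $d$ unless $\Psi$ is a travelling wave, as one sees from orbital stability backwards in time.

\noindent$(iii)$ We do not treat minimizers of moderate momentum, and we do not describe the radiation far from the ring.
\end{remarks}

In dimension one, the corresponding theorem is due to B\'ethuel, Gravejat and Smets \cite{BGS}, who adapted the method of Martel and Merle \cite{MM}. It was extended to the black soliton in \cite{GS} and to other nonlinearities in \cite{Be}. See \cite{KM,HM} for other approaches, and \cite{CJ} for multi-solitons with localized perturbations. The case of vortex rings is raised as an open question in \cite{BGS}, and also in \cite{CM}. In dimension three, asymptotic stability has been proved for the constant solution, under localized or angularly regular perturbations \cite{GNT,GHN}. The motion of rings and filaments has been described in a singular limit, on bounded intervals of the rescaled time \cite{JSm,DJMW}. We are not aware of an earlier asymptotic stability result for a non-constant travelling wave of \eqref{GP} in dimension three.

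Two obstacles have no counterpart in \cite{BGS}. First, a straight vortex carries undamped helical oscillations, the Kelvin waves, and a large ring carries approximate versions of them. We must show that none of these is an exact eigenfunction, although their damping is too weak to be computed uniformly. Second, in dimension three the Morawetz identity controls only the angular derivatives at the critical weight $1/|x|$. The non-zero background produces cubic terms with this same weight and with no sign.

The rest of the introduction states the intermediate results and deduces Theorem \ref{thm:main} from them. The letter $C$ denotes constants independent of the ring. The letter $A$ and the symbol $\lesssim$ refer to constants which may depend on it.

\subsection{The core of a ring and orbital stability}

The results of this subsection are preparatory, and are proved in the appendices. Let $V=\rho(r)e^{i\vartheta}$ be the vortex of degree one in $\R^2$. Its profile satisfies $\rho'>0$ on $[0,\infty)$, and $1-\rho^2\sim r^{-2}$, $\rho'\sim r^{-3}$ at infinity \cite{HH}. We set $n_U:=|U|^2-1$.

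\begin{prop}\label{prop:core}
Let $(U_n)$ be rings with momenta $\gp_n\to+\infty$. Up to a subsequence and to translations along the axis, there exist radii $R_n\to+\infty$ such that $U_n(R_n+s,0,z)$ converges in $C^\infty_{\rm loc}(\R^2)$ to $V(s,z)$, up to a phase factor and a reflection. Moreover,
\begin{equation}\label{eq:tail}
|n_{U_n}|+|\nabla U_n|+|\nabla^2U_n|\le C\jb{\gd}^{-3/4},
\end{equation}
where $\gd$ is the distance to the circle $\{x_1^2+x_2^2=R_n^2,\ x_3=0\}$.
\end{prop}

The phase factor and the reflection play no role, and we omit them. Let $X:=H^1(\R^3,\R)+i\dot H^1(\R^3,\R)$. The Hessian of $E-\gc P_3$ at a ring $U$ is the form
$$H(\phi):=\int|\nabla\phi|^2+n_U|\phi|^2+2\jb{U,\phi}_\C^2-2\gc\,\phi_1\partial_3\phi_2,\qquad\phi\in X,$$
associated with the real-linear operator $\cH\phi:=-\Delta\phi+i\gc\partial_3\phi+(2|U|^2-1)\phi+U^2\bar\phi$.

\begin{prop}\label{prop:H}
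Let $U$ be a ring of sufficiently large momentum.

\noindent$(i)$ The kernel of $\cH$ in $X$ is spanned by the functions $\partial_jU$. If $\phi\in X$ is not in this kernel and $\jb{i\partial_3U,\phi}=0$, then $H(\phi)>0$.

\noindent$(ii)$ There is a smooth family $U_c$ of solutions to \eqref{TW}, defined for $c\in\R^3$ near $\gc e_3$, with $U_{\gc e_3}=U$. The matrix $\partial_cP(U_c)$ is invertible, and $u=\partial_c^\alpha(U_c-1)$ satisfies, for $|\alpha|\le1$,
\begin{equation}\label{eq:decay}
|u_1|+|\nabla u|+\jb x^{-1}|u_2|\lesssim\jb x^{-3}.
\end{equation}
\end{prop}

The hydrodynamical variables of \cite{BGS} are not available, because the solutions vanish. Instead we factor out the low frequencies of the phase, in the spirit of \cite{Ge2}. Let $K$ be the convolution with a fixed smooth radial function of integral one, supported in the unit ball. For $\eps\in X$, set
\begin{equation}\label{eq:chart}
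\varphi:=K\eps_2,\qquad w:=\eps-i\varphi\in H^1,\qquad\Gamma(\eps):=e^{i\varphi}(1+w).
\end{equation}
The map $\Gamma$ is a chart of $\cX$ near the constant $1$ (Lemma \ref{lem:chart}). Let $\Xi_1,\dots,\Xi_6$ denote the functions $\partial_jU$, followed by the functions $\partial_{c_j}U_c$ at $c=\gc e_3$. We fix $Z_1,\dots,Z_6\in C_c^\infty$ with $\jb{\Xi_j,Z_k}=\delta_{jk}$.

\begin{prop}\label{prop:modul}
If $d(\Psi^0,U)$ is small enough, there exist $a,c\in C^1(\R,\R^3)$ and $\eps\in C^0(\R,X)$, depending continuously on $\Psi^0$ on bounded time intervals, such that, with $y:=x-a(t)$,
\begin{equation}\label{eq:decomp}
\Psi=U_{c(t)}(y)+h,\qquad\Phi:=1+h=\Gamma(\eps),\qquad\jb{h,Z_j(y)}=0\quad(1\le j\le6).
\end{equation}
For some $\varrho_0\ge4$ depending on $U$, and for all $t$,
\begin{gather}
\|\eps(t)\|_X+|c(t)-\gc e_3|\le\delta:=A\,d(\Psi^0,U),\label{eq:orb}\\
\beta(t):=|a'(t)-c(t)|+|c'(t)|\lesssim\|h(t)\|_{L^2(|y|\le\varrho_0-1)}\lesssim\|\eps(t)\|_{L^2(|y|\le\varrho_0)}.\label{eq:beta}
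\end{gather}
\end{prop}

\subsection{Rigidity for the linearized flow}

We identify $\C$ with $\R^2$, denote by $J$ the multiplication by $-i$, and extend $J\cH$ to $\C^2$-valued functions $\phi=(\phi_1,\phi_2)$. We use the densities
$$e_0(\phi):=|\nabla\phi|^2+|\phi_1|^2,\qquad e(\phi):=e_0(\phi)+\jb x^{-2}|\phi|^2 .$$

\begin{thm}\label{thm:rigid}
Let $U$ be a ring of sufficiently large momentum, $\omega\in\R\setminus\{0\}$ and $0\le\gamma<1$. If $J\cH\phi=-i\omega\phi$ and $\int\jb x^{-\gamma}e(\phi)<\infty$, then $\phi=0$.
\end{thm}

The proof does not estimate the damping. A mode which does not radiate must decay exponentially, at a rate which we transfer from infinity to the core, uniformly in the ring. In the limit of large rings we obtain a mode of the straight vortex with no acoustic tail, and a positivity argument excludes it. For ground states of focusing Schr\"odinger equations, embedded eigenvalues are excluded in \cite{CGP,Ki}.

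\subsection{Monotonicity for the radiation}

From now on, $e_0:=e_0(\eps)$ and $e:=e_0+\jb y^{-2}|\eps|^2$. For $t_0\in\R$ and $L\ge1$, we set
$$Q_L(t_0):=\{|t-t_0|\le L,\ |y|\le L\},\qquad M_L(t_0):=\frac1L\iint_{Q_L(t_0)}e .$$
This is the mean energy of the perturbation at scale $L$ around the ring. By the Hardy inequality, $M_L\lesssim\delta^2$. In the next three statements $\gp$ is large, $\delta$ is small depending on $U$, and $\gamma\in(0,1/50]$ is an absolute constant. The first one follows from Theorem \ref{thm:rigid} and a virial identity.

\begin{prop}\label{prop:local}
For $t_0\in\R$ and $L\ge1$, we have $\displaystyle\iint_{Q_L(t_0)}\jb y^{-\gamma}e\le AL^{1-\gamma}M_{4L}(t_0)$.
\end{prop}

This gain makes the ring a lower order perturbation at large scales. It allows us to prove an estimate with no loss at all.

\begin{prop}\label{prop:mono}
For $t_0\in\R$ and $1\le L\le L_1$, we have
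\begin{equation}\label{eq:mono}
M_L(t_0)+\int_{|t-t_0|\le L_1}\frac{dt}{\jb{t-t_0}}\int_{|y|\le|t-t_0|/8}e\ \le\ A\,M_{L_1}(t_0).
\end{equation}
\end{prop}

Finally, we bound the variation of the momentum attached to the ring,
$$\cP(t):=P(U_{c(t)})+\jb{-i\nabla h(t),U_{c(t)}(y)-1}.$$

\begin{prop}\label{prop:mom}
Let $t_1\ge t_0+2$ and $s(t):=\min\{t-t_0,t_1-t\}$. Then
\begin{equation}\label{eq:mom}
\Big|\int_{t_0}^{t_0+1}\cP-\int_{t_1-1}^{t_1}\cP\Big|\lesssim\int_{t_0}^{t_1}\frac{dt}{\jb{s(t)}}\int_{|y|\le s(t)/8}e+\sum_{k\ge0}2^{-k\gamma/2}\big(M_{2^k}(t_0)+M_{2^k}(t_1)\big).
\end{equation}
\end{prop}

\subsection{Proof of Theorem \ref{thm:main} completed}

We apply \eqref{eq:mono} with $t_0=0$ and let $L_1\to+\infty$. The quantity
$$\sigma(T):=\int_{T/2}^{+\infty}\frac{dt}{\jb t}\int_{|y|\le t/8}e$$
is finite, so it tends to $0$ as $T\to+\infty$. The set $Q_{T/16}(T)$ lies in the domain of this integral, and hence $M_{T/16}(T)\lesssim\sigma(T)$. A second application of \eqref{eq:mono}, with $t_0=T$ and $L_1=T/16$, gives
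\begin{equation}\label{eq:Mzero}
M_L(T)\to0\quad\text{as }T\to+\infty,\quad\text{for every }L\ge1 .
\end{equation}
Thus $\int_T^{T+1}\|h\|^2_{H^1(|y|\le L)}\,dt\to0$ for every $L$. As a function of $(y,t)$, $h$ is bounded in $\dot H^1$, and $\partial_th$ is bounded in $H^{-1}_{\rm loc}$ by \eqref{GP} and \eqref{eq:beta}. Therefore $h(\cdot+a(t),t)$ tends to $0$ in $H^{-1}_{\rm loc}$, hence weakly in $\dot H^1$ and strongly in $L^q_{\rm loc}$ for $q<6$. In particular $\beta(t)\to0$ and $\cP(t)-P(U_{c(t)})\to0$.

It remains to show that $c(t)$ converges. Let $t_0\to+\infty$ in \eqref{eq:mom}. The sum tends to $0$ uniformly in $t_1$, by \eqref{eq:Mzero} and the bound $M_L\lesssim\delta^2$. In the integral, let $t_j$ be the endpoint nearest to $t$. By \eqref{eq:mono}, the times with $|t-t_j|\le t_j/16$ contribute at most $A\sigma(t_j)$. At the other times $t/17\le s(t)\le t$, and they contribute at most $A\sigma(t_0)$. Since $c'(t)\to0$, we conclude that $P(U_{c(t)})$ satisfies the Cauchy criterion. The map $c\mapsto P(U_c)$ is a local diffeomorphism, so $c(t)$ has a limit $c^*$, and $a'(t)\to c^*$. The other assertions follow from \eqref{eq:decomp}, \eqref{eq:orb} and the boundedness of the energy.\qed

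\section{Proofs of the rigidity properties for the linearized flow}

By conjugation we may assume that $\omega>0$. We pass to the unknowns $u=\phi_1+i\phi_2$ and $v=\phi_1-i\phi_2$, and still write $\phi=(u,v)$. With $D=-i\nabla$, the equation becomes
\begin{equation}\label{eq:BdG}
\cB(D)\phi+\begin{pmatrix}2n_U&U^2-1\\ \bar U^2-1&2n_U\end{pmatrix}\phi=0,\qquad
\cB(\zeta):=\zeta\cdot\zeta+\begin{pmatrix}1-\omega-\gc\zeta_3&1\\1&1+\omega+\gc\zeta_3\end{pmatrix}.
\end{equation}
We set $\kappa:=(1+\jb\omega)^{1/2}$. When $\gc=0$, the eigenvalues of $\cB(\xi)$ are $|\xi|^2+\kappa^2$ and $|\xi|^2+2-\kappa^2$. The second one corresponds to sound waves. In the next two lemmas, $\gc$ is smaller than an absolute constant.

\subsection{Exponential decay at infinity}

\begin{lemma}\label{lem:exp}
Under the assumptions of Theorem \ref{thm:rigid}, $e^{b\kappa|x|}\phi\in H^2$ for every $b<0.9$.
\end{lemma}

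\begin{proof}
We use the method of Froese and Herbst \cite{FH}, in the form of a Carleman estimate \cite{Ho} for $p(\zeta):=\det\cB(\zeta)=(\zeta\cdot\zeta+1)^2-1-(\omega+\gc\zeta_3)^2$.

\step{1}{Complex zeros of $p$.}
Let $\zeta=\xi+i\tau\nu$ be a zero of $p$, with $\xi\in\R^3$, $|\nu|=1$ and $0\le\tau\le0.9\kappa$. Then $|\zeta|\le C\kappa$, so $s:=\omega+\gc\zeta_3$ lies in the disc $|s-\omega|\le\jb\omega/2$. On this disc $\mu(s):=\sqrt{1+s^2}-1$ is holomorphic, $|\mu''|\le C$ and $|\mu'|^2\le C\min\{1,|\mu|\}$. We have $p=p_+\,(\zeta\cdot\zeta-\mu)$, where $p_+=\zeta\cdot\zeta+2+\mu$ has real part at least $\kappa^2-\tau^2-C\gc\kappa>0$. Hence $\zeta\cdot\zeta=\mu(s)$, $|\mu'(s)|\le C|\zeta|$, and
\begin{equation}\label{eq:gradp}
\nabla p(\zeta)=p_+\big(2\zeta+O(\gc|\zeta|)\big).
\end{equation}
We expand $\mu$ at the real point $\omega+\gc\xi_3$, where it is non-negative. The real and imaginary parts of $\zeta\cdot\zeta=\mu(s)$ give
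\begin{equation}\label{eq:char}
|\xi|^2\ge(1-C\gc^2)\tau^2,\qquad|\xi\cdot\nu|\le C\gc|\xi|\quad\text{if }\tau>0 .
\end{equation}
Since $p(0)\ne0$, we have $|\xi|\ge\xi_0$ for some $\xi_0>0$ depending on $\omega$. In particular, $\nabla p$ does not vanish at the real zeros of $p$.

For $0\le\theta\le1$, consider the polynomials in $(\xi,\tau,\nu,\theta)$
$$S_0:=\re p(\zeta),\qquad T_0:=\tau^{-1}\im p(\zeta),\qquad B_0:=|\nabla p(\zeta)|^2-(1+\theta)|\nu\cdot\nabla p(\zeta)|^2 .$$
If $S_0=T_0=0$, then \eqref{eq:char} also holds for $\tau=0$, by \eqref{eq:gradp}, and $B_0=4|p_+|^2\big((1+O(\gc))|\xi|^2-\theta\tau^2\big)$. This is positive provided that
\begin{equation}\label{eq:alt}
\theta\le1/2\quad\text{or}\quad\tau\le\xi_0/2 .
\end{equation}
By ellipticity and compactness, there is a constant $A_1$ such that \eqref{eq:alt} implies
\begin{equation}\label{eq:pos}
A_1(S_0^2+T_0^2)+B_0\ge A_1^{-1}\jb\xi^8\quad\text{for all }\xi\in\R^3 .
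\end{equation}
Here and in the rest of this proof, the constants may depend on $\omega$.

\step{2}{$\phi$ is a Schwartz function.}
The equation expresses $\omega\phi_2$ in terms of $\Delta\phi_1$, $\phi_1$, $\partial_3\phi_2$ and $O(\jb x^{-2})\phi$. With elliptic regularity, this gives $\jb x^{-\gamma/2}\phi\in H^k$ for all $k$. Applying the cofactor matrix of $\cB(D)$ to \eqref{eq:BdG}, we get
\begin{equation}\label{eq:pD}
|p(D)\phi|\lesssim\jb x^{-2}(|\phi|+|\nabla\phi|+|\nabla^2\phi|).
\end{equation}
We recall Agmon's division theorem (\cite{Ag}, \cite[Chapter XIV]{Ho}). Let $p$ be a real elliptic polynomial whose gradient does not vanish at its real zeros. If $\jb x^{-s_0}\phi\in L^2$ and $\jb x^{s}p(D)\phi\in L^2$ with $s_0<1/2<s$, then $\jb x^{s-1}\phi\in L^2$. With \eqref{eq:pD}, each application gains one power of $\jb x$.

\step{3}{Carleman estimate.}
For $L\ge1$, let $\psi_L$ be the radial function with $\psi_L(0)=0$ and derivative
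$$\tau(r):=0.9\kappa\,(1+r/L)^{-1/4}(1+\epsilon r/L)^{-3/4}.$$
The function $\theta:=-r\tau'/\tau$ takes values in $[0,1]$, and $\theta\le1/2$ for $\epsilon r\le L/2$. So \eqref{eq:alt} holds everywhere once $\epsilon$ is fixed small enough. Write $e^{\psi_L}p(D)e^{-\psi_L}=S+iT$ with $S$ and $T$ symmetric. For $r\ge1$, we have $|\tau^{(k)}|\le C_k\tau r^{-k}$ uniformly in $L$. With $\nu=x/r$, we also have $\nabla^2\psi_L=\frac\tau r(I-(1+\theta)\nu\otimes\nu)$. Hence $S$, $T$ and $i[S,T]$ have symbols $S_0$, $\tau T_0$ and
$$\{S_0,\tau T_0\}=\nabla^2\psi_L(\nabla p,\overline{\nabla p})=\frac\tau rB_0,$$
up to terms of lower order which gain a factor $1/r$ over the respective weights $1$, $\tau$ and $\tau/r$.

Let $r_0$ be large and $L\ge r_0$. As $r\tau$ is non-decreasing, $A_1\tau\le r$ and $A_1\le r\tau$ for $r\ge r_0$. For a Schwartz function $g$ supported in $\{r\ge r_0\}$, \eqref{eq:pos} and the G\aa rding inequality give
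$$\|(S+iT)g\|_{L^2}^2\ge A_1\int\Big(\frac\tau r|Sg|^2+\frac{|Tg|^2}{r\tau}\Big)+\jb{i[S,T]g,g}\gtrsim\Big\|\sqrt{\frac\tau r}\,g\Big\|_{H^4}^2\gtrsim\|r^{-1}g\|_{H^4}^2,$$
with constants independent of $r_0$ and $L$. The weight $e^{\psi_L}$ has polynomial growth, so we may take $g=e^{\psi_L}\chi\phi$, where $\chi$ vanishes for $r\le r_0$ and equals $1$ for $r\ge r_0+1$. For $r_0$ large, the right-hand side of \eqref{eq:pD} is absorbed. Thus $\|r^{-1}e^{\psi_L}\chi\phi\|_{H^4}$ is bounded independently of $L$, and we let $L\to+\infty$.
\end{proof}

\subsection{A uniform estimate along the axis}

We write $z=x_3$. Let $\psi$ be defined by $\psi(0)=0$ and $\psi'(z)=\kappa\big(0.85+\epsilon\int_0^z\jb s^{-4/3}ds\big)$.

\begin{lemma}\label{lem:axis}
For a small absolute constant $\epsilon>0$, we have $0.84\kappa\le\psi'\le0.86\kappa$ and
$$\kappa\int\jb z^{-4/3}e^{2\psi(\pm z)}\big(\kappa^2|g|^2+|\nabla g|^2\big)\le C\int e^{2\psi(\pm z)}|\cB(D)g|^2$$
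whenever $e^{0.86\kappa|z|}g\in H^2(\R^3,\C^2)$. The constant $C$ does not depend on $\omega$ or $\gc$.
\end{lemma}

\begin{proof}
The sign of $\gc$ plays no role, so we treat the weight $\psi(z)$. We take the Fourier transform in $(x_1,x_2)$, with dual variable $\xi'$. If $|\xi'|\ge C_0\kappa$ with $C_0$ large, the estimate follows by multiplying $\cB g$ by $e^{2\psi}\bar g$ and integrating in $z$.

If $|\xi'|\le C_0\kappa$, the vector $Y=e^\psi(\kappa g,\partial_zg)$ satisfies $(\partial_z-\psi'-\kappa\mathcal A)Y=-(0,e^\psi\cB g)$, for a constant $4\times4$ matrix $\mathcal A$ of norm at most $C$. Up to an error $O(\gc)$, $\mathcal A$ is a matrix with eigenvalues
$$\pm\kappa^{-1}(|\xi'|^2+\kappa^2)^{1/2},\qquad\pm\kappa^{-1}(|\xi'|^2+2-\kappa^2)^{1/2}.$$
At most one of these lies in the strip $|\re\lambda+0.85|<0.14$. Hence $\C^4$ splits, with uniformly bounded projections, into two invariant subspaces of $\mathcal A$. On the first one, all eigenvalues satisfy $|\re\lambda+0.85|\ge0.05$. The second one has dimension at most one.

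On the first subspace, the Plancherel formula gives $\kappa\|Y\|_{L^2}\le C\|(\partial_z-0.85\kappa-\kappa\mathcal A)Y\|_{L^2}$. For $\epsilon$ small, we may replace $0.85\kappa$ by $\psi'$. On the second one, with eigenvalue $\lambda$,
$$\|(\partial_z-\psi'-\kappa\lambda)Y\|_{L^2}^2=\|(\partial_z-i\kappa\im\lambda)Y\|_{L^2}^2+\|(\psi'+\kappa\re\lambda)Y\|_{L^2}^2+\int\psi''|Y|^2 .$$
Since $\psi''=\epsilon\kappa\jb z^{-4/3}$, the lemma follows.
\end{proof}

\subsection{Modes of the straight vortex}

We use the theorem of del Pino, Felmer and Kowalczyk \cite{DFK}. On the space of functions for which the three terms are integrable, the form
$$H_V(\phi):=\int_{\R^2}|\nabla\phi|^2-(1-\rho^2)|\phi|^2+2\jb{V,\phi}_\C^2$$
is non-negative, and it vanishes only on $\Span(\partial_sV,\partial_zV)$.

\begin{lemma}\label{lem:straight}
Let $k,\omega\ge0$, and let $(u,v)\in H^1(\R^2)^2$ solve
$$(-\Delta+k^2+2\rho^2-1-\omega)u+V^2v=0,\qquad(-\Delta+k^2+2\rho^2-1+\omega)v+\bar V^2u=0 .$$
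If $e^{0.83\kappa|z|}(u,v)\in L^2(\R^2)^2$, then $u=v=0$.
\end{lemma}

\begin{proof}
For $\omega=0$ this follows from \cite{DFK}, since no non-zero derivative of first order of $V$ is in $L^2$. Let $\omega>0$, and assume that $(u,v)\ne0$.

\step{1}{Selection of one angular mode.}
Multiplying the system by $(\bar u,\bar v)$ gives $k^2\le1+\omega$. Since $\frac43+\omega\le\frac53\jb\omega$,
$$\Lambda:=k^2+2-\kappa^2\le2+\omega-\jb\omega\le\tfrac23\kappa^2<(0.82\kappa)^2 .$$
The system preserves the modes $(u,v)=(a(r)e^{i(l+1)\vartheta},b(r)e^{i(l-1)\vartheta})$, $l\in\mathbb Z$. If $\Lambda<0$, we choose any non-zero mode of $(u,v)$. If $\Lambda\ge0$, the potential matrix in mode $l$ is bounded below by $((|l|-1)^2-C)/r^2$, so only finitely many modes occur. They are linearly independent on the arc $|\sin\vartheta|\ge0.99$. Hence each of them satisfies $e^{0.82\kappa r}(a,b)\in L^2$, and we choose a non-zero one.

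We may take $a$ and $b$ real. The pair $\sqrt r\,(a,b)$ solves $Y''=(\mathcal A+O(r^{-2}))Y$, where the constant matrix $\mathcal A$ has eigenvalues $\Lambda$ and $k^2+\kappa^2$. By the Levinson theorem, in both cases the decay of the mode leaves only one possibility, up to a constant factor:
$$(a,b)=r^{-1/2}e^{-\sqrt{k^2+\kappa^2}\,r}\big((1,\omega+\jb\omega)+o(1)\big)\quad\text{as }r\to+\infty .$$
So $f:=a+b$ and $g:=b-a$ are positive for large $r$. With $q:=2l/r^2-\omega$ and $\cL_0:=-\partial_r^2-\frac1r\partial_r+\frac{l^2+1}{r^2}+k^2+2\rho^2-1$, they solve
\begin{equation}\label{eq:fg}
(\cL_0+\rho^2)f=qg,\qquad(\cL_0-\rho^2)g=qf .
\end{equation}

\step{2}{Positivity.}
We propagate this sign information inwards, an idea used in dimension one in \cite{CGP}. Assume that $l\ne0$. The positive functions $f_0=\rho'$ and $g_0=\rho/r$ solve \eqref{eq:fg} for $l=1$ and $k=\omega=0$. Set $F=f/f_0$, $G=g/g_0$ and $\alpha=k^2+(l^2-1)/r^2\ge0$. Then
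$$\frac1r(rf_0^2F')'=\alpha f_0^2F+f_0g_0\Big(\frac{2F}{r^2}-qG\Big),\qquad\frac1r(rg_0^2G')'=\alpha g_0^2G+f_0g_0\Big(\frac{2G}{r^2}-qF\Big).$$
The set $\{q\le0\}$ is an interval containing a neighbourhood of infinity. On this interval, as long as $F$ and $G$ are positive, integration from infinity shows that they are decreasing. So they remain positive on the whole interval. Now $I:=r(f_0^2FF'+g_0^2GG')$ satisfies
$$\frac{I'}r=f_0^2F'^2+g_0^2G'^2+\Big[\alpha(f^2+g^2)+\frac2{r^2}f_0g_0(F^2+G^2)-2qfg\Big].$$
The bracket is non-negative where $q\le0$, because $fg>0$ there. Where $q>0$, it is at least $2|fg|(\alpha+2/r^2-q)\ge2|fg|(l-1)^2/r^2$. Since $I$ vanishes at $0$ and at infinity, $F$ is constant. This contradicts the exponential decay of $f$.

If $l=0$, we take $f_0=g_0=\rho$. The right-hand sides become $\rho^2((k^2+2\rho^2)F+\omega G)$ and $\rho^2(k^2G+\omega F)$. Then $F$ and $G$ are positive everywhere, and we conclude in the same way.
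\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}

Assume that there are rings $U_n$ as in Proposition \ref{prop:core}, with non-zero solutions $\phi_n$ of \eqref{eq:BdG} at frequencies $\omega_n>0$. By axial symmetry, we may assume that $\phi_n$ depends on the azimuthal angle $\theta$ through a factor $e^{im_n\theta}$. We drop the index $n$.

By \eqref{eq:tail}, $|U|\ge1/2$ for $\gd\ge d_0$, with $d_0$ fixed. Let $\chi$ be a cut-off function of $\gd$, equal to $1$ for $\gd\le d_0$. Both functions $g=\chi\phi$ and $g=(1-\chi)|U|^{-1}(\bar Uu,Uv)$ satisfy
$$|\cB(D)g|\le C\jb\gd^{-3/4}(|\phi|+|\nabla\phi|),$$
with $C$ independent of $n$ and $\omega$. Lemma \ref{lem:exp} allows us to apply Lemma \ref{lem:axis} to them:
$$\kappa\int\jb z^{-4/3}e^{2\psi(\pm z)}(\kappa^2|\phi|^2+|\nabla\phi|^2)\le C\int\jb\gd^{-3/2}e^{2\psi(\pm z)}(|\phi|^2+|\nabla\phi|^2).$$
As $|z|\le\gd$, this shows first that $\kappa$ and $\omega$ are bounded. Next, we absorb the part $\gd\ge d_1$ of the right-hand side, for a large fixed $d_1$. With the Caccioppoli inequality, we obtain
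$$\int e^{1.66\kappa|z|}(|\phi|^2+|\nabla\phi|^2)\le C\int_{\gd\le d_1}(|\phi|^2+|\nabla\phi|^2)\le C\int_{\gd\le d_1+1}|\phi|^2 .$$
Since $|\nabla\phi|^2\ge m^2|\phi|^2/(x_1^2+x_2^2)$, the ratio $m/R$ is bounded as well. We normalize the last integral to be $R$. Along a subsequence, $\omega$ converges, $|m|/R\to k$, and $\phi(R+s,0,z)$ converges weakly in $H^1_{\rm loc}(\R^2)$ to a non-zero pair. This pair satisfies the assumptions of Lemma \ref{lem:straight}, which is a contradiction.\qed

\section{Proofs of the monotonicity properties for the radiation}

By Lemma \ref{lem:chart} and continuous dependence, it suffices to prove Propositions \ref{prop:local}, \ref{prop:mono} and \ref{prop:mom} for $\Psi^0\in1+H^\infty$. Then $\eps\in C^1(\R,H^k)$ for all $k$, which justifies the computations below. We fix a smooth even function $\chi_0$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We take $\delta$ so small that $|a'|\le2\gc$.

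\subsection{A virial identity}

Let $n:=|\Phi|^2-1=2w_1+|w|^2$, $m_0:=2\jb{U_c-1,h}_\C$ and $\Theta:=c'\cdot\partial_cU_c$, where $U_c$ is evaluated at $y$. We have $|\Psi|^2-1=n_{U_c}+n+m_0$. From \eqref{GP} and \eqref{TW},
\begin{equation}\label{eq:Phi}
i\partial_t\Phi+\Delta\Phi-n\Phi=f:=m\Phi+\tilde f,
\end{equation}
with the real potential $m:=m_0+\Theta_2$ and
$$\tilde f:=n_{U_c}h+(n+m_0)(U_c-1)+i(a'-c)\cdot\nabla U_c-i\Theta_1-\Theta_2h .$$
In terms of $\eps$, this reads
\begin{equation}\label{eq:eps}
\begin{gathered}
i\partial_t\eps+\Delta\eps-2\eps_1=\cN+e^{-i\varphi}f,\\
\cN:=(\partial_t\varphi-i\Delta\varphi+n)w-2i\nabla\varphi\cdot\nabla w+|\nabla\varphi|^2(1+w)+|w|^2 .
\end{gathered}
\end{equation}
We introduce the densities
\begin{align*}
\tilde e&:=|w|^2+|\nabla w|^2+|\nabla\varphi|^2+\delta^{-1}(|w|^3+|w|^4),\\
\cF&:=\big(\jb y|\nabla m|+|m|\big)(|w|+|w|^2)+|\tilde f|\big(\jb y|\nabla\Phi|+|w|+|\varphi|\big).
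\end{align*}
The function $\varphi$ and all its space derivatives are $O(\delta)$ in $L^\infty$, and $|h|\le|w|+|\varphi|$. By \eqref{eq:decay},
$$|\nabla m|+\jb y^{-1}|m|+|\tilde f|\lesssim\jb y^{-2}\big(|\nabla h|+|n|+\beta|h|\big)+\jb y^{-3}(|h|+\beta).$$
Let $B$ be a unit ball centred at $y_0$, and $2B$ its double. The Poincar\'e and Sobolev inequalities give
\begin{gather}
\int_B\tilde e\lesssim\int_{2B}e_0,\qquad\int_B|f|^2\lesssim\jb{y_0}^{-2}\int_{2B}e+\beta^2\jb{y_0}^{-4},\label{eq:loc1}\\
\int_B\cF\lesssim\big(\jb{y_0}^{-1/2}+\beta\big)\int_{2B}e+\beta^2\jb{y_0}^{-7/2}.\label{eq:loc2}
\end{gather}
In particular $\|f\|_{L^2}\lesssim\delta$. Applying $K$ to the real part of \eqref{eq:eps}, we get
\begin{equation}\label{eq:phit}
\partial_t\varphi=\psi-K\re(\cN+e^{-i\varphi}f),\qquad\psi:=K(\Delta-2)\eps_1 .
\end{equation}
Since $\|\cN\|_{L^2}\lesssim\delta\|\partial_t\varphi\|_{L^\infty}+\delta^2$, it follows that $\|\partial_t\varphi\|_{L^\infty}\lesssim\delta$.

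The momentum and Lagrangian densities of $\Phi$ are
$$\bp:=n\nabla\varphi+2w_1\nabla w_2=2\eps_1\nabla\eps_2+|w|^2\nabla\varphi,\qquad\cL:=-n\partial_t\varphi-2w_1\partial_tw_2-|\nabla\Phi|^2-\tfrac12n^2 .$$
As $\nabla\Phi=e^{i\varphi}(\nabla\eps+iw\nabla\varphi)$, we have $\cL=\cL_2+\cL_3+\cL_4$, with
\begin{align*}
\cL_2&=-2\eps_1\partial_t\eps_2-|\nabla\eps|^2-2\eps_1^2,\qquad\cL_4=-|w|^2|\nabla\varphi|^2-\tfrac12|w|^4,\\
\cL_3&=-|w|^2\partial_t\varphi-2w_1|\nabla\varphi|^2-2\nabla\varphi\cdot\im(\bar w\nabla w)-2w_1|w|^2 .
\end{align*}
We set $\cM:=\cL_3+2\cL_4$. We have the pointwise bounds
\begin{equation}\label{eq:crude}
|\cL_3|+|\cL_4|+|\eps_1\cN|+|\bp-2\eps_1\nabla\eps_2|+\big|\jb{\partial_k\Phi,\partial_l\Phi}_\C-\jb{\partial_k\eps,\partial_l\eps}_\C\big|\lesssim\delta\tilde e .
\end{equation}

\begin{lemma}\label{lem:virial}
Let $F$ be a vector field and $q$ a function, both smooth in $x$, Lipschitz and compactly supported in $t$, and bounded with their derivatives. Set $g:=\nabla\cdot F-2q$ and
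\begin{align*}
\cQ:={}&2\sum_{k,l}\partial_lF_k\jb{\partial_k\Phi,\partial_l\Phi}_\C+g\big(|\nabla\eps_1|^2+2\eps_1^2-|\nabla\eps_2|^2\big)\\
&-(\Delta g)\eps_1^2-(\Delta q)|\eps|^2+\partial_tF\cdot\bp+2(\partial_tq)\eps_1\eps_2 .
\end{align*}
Then
$$\Big|\iint(\cQ-q\cM)\Big|\lesssim\delta\iint(|g|+|\nabla_{t,x}q|)\,\tilde e+\iint\big(\jb y^{-1}|F|+|\nabla F|+|q|\big)\cF .$$
\end{lemma}

\begin{proof}
The density $\cL$ differs from $-\im(\bar\Phi\partial_t\Phi)-|\nabla\Phi|^2-n^2/2$ by $\partial_t(\eps_2-w_1w_2)$. For a variation $(\dot\varphi,\dot w)$ of $(\varphi,w)$, equation \eqref{eq:Phi} therefore gives
$$\dot\cL=2\jb{f,\dot\Phi}_\C-\partial_t(n\dot\varphi+2w_1\dot w_2)-2\nabla\cdot\jb{\nabla\Phi,\dot\Phi}_\C .$$
We take $(\dot\varphi,\dot w)=\partial_k(\varphi,w)$ and multiply by $F_k$. We then take $(\dot\varphi,\dot w)=(\varphi,w)$, for which $\dot\cL=2\cL+\cM$ and $\dot\Phi=\Phi^\flat:=e^{i\varphi}w+i\varphi\Phi$, and multiply by $q$. Adding and integrating, we find
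\begin{multline*}
\iint2\sum_{k,l}\partial_lF_k\jb{\partial_k\Phi,\partial_l\Phi}_\C+g\cL-q\cM+\partial_tF\cdot\bp+\partial_tq\,(2\eps_1\eps_2+|w|^2\varphi)+2\nabla q\cdot\jb{\nabla\Phi,\Phi^\flat}_\C\\
=-2\iint\jb{f,F\cdot\nabla\Phi+q\Phi^\flat}_\C .
\end{multline*}
On the left, $2\jb{\nabla\Phi,\Phi^\flat}_\C=\nabla|\eps|^2+O(\delta\tilde e)$ and, by \eqref{eq:eps},
$$\cL_2=-\Delta(\eps_1^2)+|\nabla\eps_1|^2+2\eps_1^2-|\nabla\eps_2|^2+2\eps_1\re(\cN+e^{-i\varphi}f),$$
where $|\eps_1f|\le\cF$. On the right, the part $m\Phi$ of $f$ contributes $\iint n\nabla\cdot(mF)-2qm(w_1+|w|^2)$. The lemma follows from \eqref{eq:crude} and the definition of $\cF$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}

The statement is trivial for bounded $L$, so we take $L$ large. We work in the variable $y$, write $B_\varrho=\{|y|\le\varrho\}$, and set $\vartheta(t):=\chi_0((t-t_0)/L)$.

\step{1}{Virial estimate.}
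Let $q:=\vartheta^2\chi_0(|y|/L)^2\jb y^{-\gamma}$, $F:=qy$ and $I:=\iint qe$. In Lemma \ref{lem:virial}, the terms in which a cut-off is differentiated are $O(L^{1-\gamma}M_{4L})$. Apart from those,
$$\partial_lF_k=q(\delta_{kl}+O(\gamma)),\quad g=q(1+O(\gamma)),\quad|\Delta g|+|\Delta q|\le\frac{C\gamma q}{\jb y^2},\quad|\partial_tF|+\jb y|\partial_tq|\le C\gc q .$$
Hence $\cQ\ge q(e_0-C(\gamma+\gc)e-A\delta\tilde e)$. The Hardy inequality for $\sqrt q\,\eps$ gives $I\le C\iint qe_0+CL^{1-\gamma}M_{4L}$. For $\gamma$ and $\gc$ below an absolute constant, and $\delta$ small, we obtain from \eqref{eq:loc1} and \eqref{eq:crude}
$$I\lesssim\iint q\cF+L^{1-\gamma}M_{4L}.$$
Outside $B_{\varrho-1}$ we use \eqref{eq:loc2} and \eqref{eq:beta}, with $\varrho\ge\varrho_0$ so large that the terms containing $e$ are absorbed. Each product in $\cF$ has a factor without derivative, so that $\int_{B_{\varrho-1}}\cF\le A_\varrho\|\eps\|_{H^1(B_\varrho)}\|\eps\|_{L^4(B_\varrho)}$. We interpolate the $L^4$ norm between $L^2$ and $H^1$, and recall that $\|h-\eps\|_{H^1(B_\varrho)}\lesssim\delta\|\eps\|_{H^1(B_{\varrho+1})}$. This yields
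\begin{equation}\label{eq:I}
I\le A_1\int\vartheta^2\|h\|_{L^2(B_\varrho)}^2\,dt+AL^{1-\gamma}M_{4L}.
\end{equation}

\step{2}{A resolvent estimate.}
Let $\Pi\phi:=\phi-\sum_j\jb{\phi,Z_j}\Xi_j$, extended to $\C^2$-valued functions. We claim that for every $\eta>0$ there exists $\varrho'\ge\varrho$ such that
\begin{equation}\label{eq:resolv}
\|\phi\|_{L^2(B_\varrho)}^2\le\eta\int_{B_{\varrho'}}\jb y^{-\gamma}e(\phi)+\varrho'\|(i\omega+\Pi J\cH)\phi\|_{H^{-1}(B_{\varrho'})}^2,
\end{equation}
for all $\omega\in\R$ and all $\phi\in H^1_{\rm loc}$ with $\Pi\phi=\phi$.

Otherwise there are counterexamples $(\omega_k,\phi_k)$ with $\varrho'=k$ and $\|\phi_k\|_{L^2(B_\varrho)}=1$. A subsequence converges weakly in $H^1_{\rm loc}$ to some $\phi=\Pi\phi\ne0$, with $\int\jb y^{-\gamma}e(\phi)<\infty$. Since $\omega_k\phi_k$ is bounded in $H^{-1}(B_\varrho)$, we may assume that $\omega_k\to\omega$. Then $(i\omega+J\cH)\phi$ belongs to $\mathcal Z:=\Span(\Xi_j)$. Differentiating \eqref{TW} gives $J\cH\partial_jU=0$ and $J\cH\partial_{c_j}U_c=-\partial_jU$. If $\omega\ne0$, the operator $i\omega+J\cH$ is thus invertible on $\mathcal Z$. Theorem \ref{thm:rigid} shows that $\phi\in\mathcal Z$, which contradicts $\phi=\Pi\phi\ne0$.

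If $\omega=0$, we may take $\phi$ with values in $\R^2\simeq\C$. Then $\cH\phi=i\alpha\cdot\nabla U+i\alpha'\cdot\partial_cU_c$ for some $\alpha,\alpha'\in\R^3$. Testing with $\partial_jU$ gives $\alpha'\cdot\partial_cP(U_c)=0$, so $\alpha'=0$. Adding an element of $\mathcal Z$ to $\phi$, we get a solution $\phi'$ of $\cH\phi'=0$. We test this equation with $\mu_\Lambda\phi'$, where $\mu_\Lambda=\jb{y/\Lambda}^{-\gamma}$ and $\Lambda\ge1$. In both computations a cut-off at infinity is removed using $\int\jb y^{-\gamma}e(\phi)<\infty$. By \eqref{eq:decay} and the Hardy inequality,
$$\int\mu_\Lambda e(\phi')\le C(\gamma+\gc)\int\mu_\Lambda e(\phi')+A\int\jb y^{-1}e(\phi').$$
Letting $\Lambda\to+\infty$, we find that $\phi'\in X$. Proposition \ref{prop:H} gives again $\phi\in\mathcal Z$, and \eqref{eq:resolv} is proved.

\step{3}{End of the proof.}
In the variables $(y,t)$, we have
\begin{equation}\label{eq:h}
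\partial_th=J\cH h+(a'-c)\cdot\nabla U_c-c'\cdot\partial_cU_c+O\big((\delta+\beta)|\nabla h|+\delta|h|+|h|^2+|h|^3\big).
\end{equation}
Since $\Pi h=h$, it follows from \eqref{eq:beta} that $\|\partial_th-\Pi J\cH h\|_{L^2(B_{\varrho'})}\le A_{\varrho'}\delta\|h\|_{H^1(B_{\varrho'})}$. We apply \eqref{eq:resolv} to the Fourier transform in time of $\vartheta h$. For $\delta$ small and $L$ large depending on $\varrho'$, the Plancherel formula gives
$$\int\vartheta^2\|h\|_{L^2(B_\varrho)}^2\,dt\le(2\eta+A_{\varrho'}\delta^2)I+A_{\varrho'}L^{-1}M_{4L}.$$
We choose $\eta=1/(8A_1)$ and insert this in \eqref{eq:I}.\qed

\medskip
We record two consequences, valid for $L\ge\varrho_0$:
\begin{equation}\label{eq:force}
\int_{|t-t_0|\le L}\beta^2\lesssim L^{1-\gamma}M_{4L}(t_0),\qquad\iint_{Q_L(t_0)}\cF\lesssim L^{1-\gamma/2}M_{8L}(t_0).
\end{equation}
The first one follows from \eqref{eq:beta}. The second one follows from \eqref{eq:loc2} and the inequality
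$$\beta\int_{B_{2L}}e\lesssim L^{\gamma/2}\beta^2+L^{-\gamma/2}\delta^2\int_{B_{2L}}e .$$

\subsection{The cubic terms}

The bound \eqref{eq:crude} involves the full energy density. We now show that, on average over a large box, $\cM$ is controlled by the derivatives in two directions only. The reason is that almost parallel waves do not resonate.

We fix a non-negative $\chi_1\in C_c^\infty(\R^4)$, supported in the unit ball, with $\int\chi_1^3=1$. Given $\lambda\ge100$ and a point $(t_*,x_*)$, we set $\chi:=\chi_1((t-t_*,x-x_*)/\lambda)$ and $B:=B(x_*,2\lambda)$. Let $\nabla_\perp$ be the gradient along an arbitrary fixed plane, and
$$\cE(t)^2:=\int_B\big(e_0+\lambda^{-2}|\eps|^2+|f|^2\big)\lesssim\delta^2,\qquad G(t)^2:=\int_B\big(|\nabla_\perp\eps|^2+\lambda^{1/2}|f|^2\big)+\lambda^{-1/20}\cE(t)^2 .$$

\begin{lemma}\label{lem:cubic}
We have $\displaystyle\Big|\iint\chi^3\cM\Big|+\iint\chi^3|w|^2|\nabla\varphi|^2\lesssim\delta\int_{|t-t_*|\le\lambda}G(t)^2\,dt$.
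\end{lemma}

\begin{proof}
We call negligible a quantity bounded by the right-hand side. We choose coordinates $(x_1,x_\perp)$ adapted to the plane, and write $L^pL^q=L^p_{x_1}L^q_{x_\perp}$. For dyadic $N$, let $P_N$ be the Fourier projection on $\{N\le|\xi|<2N\}$, $\uN:=\min\{N,1\}$ and $\oN:=\max\{N,1\}$.

\step{1}{Product estimates.}
Say that $W$ is controlled if $\|W\|_{H^1}\lesssim\cE$ and $\|\nabla_\perp W\|_{L^2}\lesssim G$. The anisotropic Sobolev inequality $\|W\|_{L^6}^3\le C\|\partial_1W\|_{L^2}\|\nabla_\perp W\|_{L^2}^2$, and the Gagliardo-Nirenberg inequality in $x_\perp$, give
\begin{equation}\label{eq:W}
\|W\|_{L^6}+\|W\|_{L^2L^6}\lesssim\delta^{1/3}G^{2/3},\qquad\|W\|_{L^4}^2+\|W\|_{L^2L^4}^2\lesssim\delta G .
\end{equation}
After multiplication by a cut-off at scale $\lambda$ supported well inside $B$, the functions $w$, $\nabla\varphi$, $\Delta\varphi$ and $\psi$ are controlled. Call $W_0$ their collection. From \eqref{eq:phit}, the bound $|\partial_t\varphi|\lesssim\delta$ and the identity $\nabla\varphi\cdot\nabla w=\nabla\cdot(w\nabla\varphi)-w\Delta\varphi$, we get $|\partial_t\varphi(x)|\lesssim\|W_0\|_{L^4(B(x,1))}+\|f\|_{L^2(B(x,1))}+|\psi(x)|$, where $|\psi(x)|\lesssim\|w\|_{L^4(B(x,1))}$. Inserting this in \eqref{eq:phit} again yields
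$$\|\partial_t\varphi-\psi\|_{H^1(B(x_*,3\lambda/2))}\lesssim\|W_0\|_{L^4}^2+\|f\|_{L^2(B)}\lesssim\min\{\cE,G\}.$$
So $\partial_t\varphi$ is also controlled after a cut-off. By \eqref{eq:W}, the quartic terms of the lemma are negligible, and we may replace $\partial_t\varphi$ by $\psi$ in $\cL_3$. Let $\mathcal C(\eps)$ be the resulting cubic expression. It is built from $w$, $\nabla\varphi$ and $\psi$, which depend linearly on $\eps$.

Let $\cR$ be a product $WW'$, $WW'W''$ or $W\partial_kW'$ of controlled functions. Then
\begin{equation}\label{eq:R}
\big\||D_\perp|^{-1/3}P_N\cR\big\|_{L^2}\lesssim N^{1/6}\uN^{1/3}\delta^{4/3}G^{2/3},\qquad\|P_{<1}\cR\|_{L^2}\lesssim\delta G .
\end{equation}
Indeed, $\cR$ is the product of $W$ and a function of size $\delta$ in $L^2$. So its norms in $L^{3/2}$ and $L^1L^{3/2}$ are $O(\delta^{4/3}G^{2/3})$. The first bound follows from the embedding $L^{3/2}(\R^2)\subset\dot H^{-1/3}(\R^2)$ and the Bernstein inequality in $x_1$. The second bound follows from \eqref{eq:W} for $WW'$ in $L^2$ and for $WW'W''$ in $L^1$. For $W\partial_kW'$, we use that $P_{<1}$ maps $L^1L^2$ to $L^2$. Only pairs of bounded or comparable frequencies $N\sim N'$ contribute. The latter give
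$$\sum_{N\sim N'\ge1}N\big(\|P_NW\|_{L^2}\|\nabla_\perp P_NW\|_{L^2}\|P_{N'}W'\|_{L^2}\|\nabla_\perp P_{N'}W'\|_{L^2}\big)^{1/2}\lesssim\delta G .$$

\step{2}{Reduction to a scalar equation.}
As in \cite{GNT}, we correct the real part by a quadratic term. Set $\tilde\eps_1:=\eps_1+\frac12K|w|^2=(1-K)\eps_1+\frac12Kn$ and $u:=\chi(\tilde\eps_1+i\eps_2)$. The fields $w$, $\nabla\varphi$, $\Delta\varphi$, $\psi$ attached to $u$ equal $\chi$ times those attached to $\eps$, up to two errors. The commutators with $\chi$ give an error $r_1$ with $\|r_1\|_{L^2}\lesssim\cE$ and $\|\nabla r_1\|_{L^2}\lesssim\lambda^{-1}\cE$. It changes the integral of $\mathcal C$ by $O(\lambda^{-1/2}\cE^3)$. The quadratic correction gives an error $r_2$ with $\|r_2\|_{H^1}\lesssim\delta\min\{\cE,G\}$. It does not affect $\varphi$, and by \eqref{eq:W} it changes this integral by $O(\delta^2G^2)$, after an integration by parts in the term $r_2\nabla\varphi\cdot\nabla w$. It thus remains to show that $\iint\mathcal C(u)$ is negligible.

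Let $j':=n\nabla\varphi+\im(\bar w\nabla w)$. Equation \eqref{eq:Phi} implies $\partial_tn+2\nabla\cdot(\nabla\eps_2+j')=2\im(\bar\Phi f)$. With \eqref{eq:eps}, we get
\begin{align*}
\partial_t\tilde\eps_1+\Delta\eps_2&=(1-K)\im(\cN+e^{-i\varphi}f)-\nabla\cdot Kj'+K\im(\bar\Phi f),\\
\partial_t\eps_2+(2-\Delta)\tilde\eps_1&=-\re(\cN+e^{-i\varphi}f)+\tfrac12(2-\Delta)K|w|^2 .
\end{align*}
Let $\Omega:=|D|\sqrt{2-\Delta}$, $\cU:=|D|/\sqrt{2-\Delta}$ and $v:=u_1+i\,\cU u_2$. The operators $\cU^{-1}(1-K)$ and $\cU^{-1}\nabla K$ are bounded Fourier multipliers, and $\|\cU(\eps_2\partial_t\chi)\|_{L^2}\le\|\nabla(\eps_2\partial_t\chi)\|_{L^2}\lesssim\lambda^{-1}\cE$. Hence $\|v\|_{H^1}\lesssim\cE$ and
\begin{equation}\label{eq:v}
(\partial_t+i\Omega)v=\cU\cR+r,\qquad\|r\|_{L^2}\lesssim\lambda^{-1}\cE+\|f\|_{L^2(B)}\lesssim\lambda^{-1/4}G .
\end{equation}
Here $\cR$ is a sum of bounded multipliers applied to products as in Step 1, so it satisfies \eqref{eq:R}. Moreover, $\mathcal C(u)$ is a sum of terms $v^1v^2v^3$ and $v^1v^2\partial_kv^3$, where each $v^j$ is a bounded multiplier applied to $v$ or $\bar v$.

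\step{3}{Transverse derivatives of $v$.}
Let $\nu\sim\lambda^{-1/10}$ be dyadic, and set
$$a_N:=\oN\|P_Nv\|_{L^2},\qquad g_N:=\uN^{-1}\|\nabla_\perp P_Nv\|_{L^2},\qquad\tilde G^2:=\sum_{N\ge\nu}g_N^2 .$$
We have $\sum a_N^2\lesssim\cE^2$, and we claim that $\int\tilde G^2dt\lesssim\int G^2dt$. The contribution of $v_2$ to $\tilde G$ is bounded by $\|P_{\ge\nu}\nabla_\perp(\chi\eps_2)\|_{L^2}\lesssim G+(\nu\lambda)^{-1}\cE\lesssim G$. That of $v_1$ at frequencies $N\ge1$ is $O(G)$ as well. For $\nu\le N<1$, let $T=\partial_kP_N$ with $\partial_k$ a transverse derivative. We integrate in time the derivative of $\im\int(\Omega^{-1}Tv)(Tv)$. By \eqref{eq:v},
$$\Big|\iint|Tv_1|^2-|Tv_2|^2\Big|\lesssim\int\big(N\|P_N\cR\|_{L^2}+\|P_Nr\|_{L^2}\big)\|Tv\|_{L^2}\,dt .$$
We divide by $N^2$ and sum over $N$. The claim follows from the second bound in \eqref{eq:R}, since $\nu^{-1}\|r\|_{L^2}\lesssim G$.

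\step{4}{The trilinear estimate.}
We decompose the three factors into dyadic pieces, with frequencies $N\ge N'\ge M$. Necessarily $N'\sim N$. The derivative, if any, costs at most $\oN$. So we have to bound $\sum\oN\,|\iint v^1_Nv^2_{N'}v^3_M|$. The product law for homogeneous Sobolev spaces in $\R^2$, and the Bernstein inequality in $x_1$ for the last factor, give
\begin{equation}\label{eq:T}
\Big|\int v^1_Nv^2_{N'}v^3_M\Big|\lesssim M^{1/2}\big\||D_\perp|^{s_1}v^1_N\big\|_{L^2}\big\||D_\perp|^{s_2}v^2_{N'}\big\|_{L^2}\big\||D_\perp|^{s_3}v^3_M\big\|_{L^2},
\end{equation}
when $(s_1,s_2,s_3)$ is a permutation of $(0,\frac12,\frac12)$ or of $(-\frac13,\frac23,\frac23)$. For $0\le s\le1$,
\begin{equation}\label{eq:interp}
\big\||D_\perp|^sv^j_N\big\|_{L^2}\lesssim(a_N/\oN)^{1-s}(\uN g_N)^s .
\end{equation}

\emph{Very low frequencies.} We use \eqref{eq:T} with $s_3=0$, and $|\xi_\perp|\le|\xi|$. The terms with $M<\nu$ contribute at most $\nu^{1/2}\cE^3\lesssim\delta G^2$ at each time. From now on $M\ge\nu$.

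\emph{Oblique waves.} We split each factor in two parts, according to whether $|\xi_\perp|>\epsilon\uN|\xi|$ or not, where $\epsilon$ is a small absolute constant. Consider a product in which one factor is of the first kind, and give this factor the exponent $0$ in \eqref{eq:T}. If it has frequency $M$, its norm is $O(\uM g_M/(M\uN))$. If it has frequency $N$ or $N'$, its norm is $O(\tilde G/N)$. By \eqref{eq:interp}, and with the weight $\oN$, we obtain respectively the bounds
$$\uM M^{-1/2}g_M\,(a_Ng_Na_{N'}g_{N'})^{1/2}\qquad\text{and}\qquad\uM N^{-1/2}\,\delta\tilde G^2 .$$
In both cases the sum over $M\le N'\sim N$ is $O(\delta\tilde G^2)$, whose integral is negligible.

\emph{Parallel waves.} We are left with three frequencies of sum zero, which make an angle $O(\epsilon\uN)$ with the $x_1$-axis. Their moduli $k_1\ge k_2\ge k_3$ satisfy $k_1=k_2+k_3-O(\epsilon^2\uN^2M)$. Since $\Omega(k)=k\sqrt{2+k^2}$,
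$$\Omega(k_2+k_3)-\Omega(k_2)-\Omega(k_3)\ge k_3\Big(\sqrt{2+(k_2+k_3)^2}-\sqrt{2+k_3^2}\Big)\ge C^{-1}MN\uN .$$
As $\Omega'\le C\oN$, we get for $\epsilon$ small and for all signs
$$|\pm\Omega(k_1)\pm\Omega(k_2)\pm\Omega(k_3)|\ge10\,\mu,\qquad\mu:=C^{-1}MN\uN .$$
Following Bourgain \cite{Bo}, we split $v$ by means of the space-time multiplier $Q=\chi_0((D_t+\Omega)/\mu)$. It is bounded on $L^p_tL^2_x$, and
$$\|(1-Q)v\|_{L^p_tL^2_x}\le C\mu^{-1}\|(\partial_t+i\Omega)v\|_{L^p_tL^2_x}.$$
The integral vanishes if all three factors come from $Qv$. So one of them comes from $(1-Q)v$, and we use \eqref{eq:v} for it.

For the term $\cU\cR$, we give this factor the exponent $-\frac13$ in \eqref{eq:T}, and place all three factors in $L^3_t$. By \eqref{eq:R} and \eqref{eq:interp}, and since $\oN/\mu=C/(M\uN^2)$, we obtain $\delta^2\int G^2dt$ multiplied by
$$\min\{N^{1/6},N^{-1/6}\}\min\{M^{1/6},M^{-5/6}\}\qquad\text{or}\qquad N^{-2/3}M^{-1/3}\uM^{4/3}.$$
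The first expression occurs when the distinguished factor has frequency $N$ or $N'$, and the second one when it has frequency $M$. Both are summable over $M\le N$.

For the term $r$, we give this factor the exponent $0$, use $|\xi_\perp|\le|\xi|$, and place the factors in $L^2_t$, $L^2_t$ and $L^\infty_t$. We obtain $\delta\|\cE\|_{L^2_t}\|r\|_{L^2_{t,x}}$ multiplied by $\uN^{-3/2}\oN^{-1/2}\overline M^{-1}$ or by $M^{-1/2}N^{-1}$. The sum over $\nu\le M\le N$ is $O(\nu^{-3/2})$. Since $\cE\le\lambda^{1/40}G$ and $\frac3{20}+\frac1{40}<\frac14$, this term is negligible too.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mono}}

We may assume that $t_0=0$ and $a(0)=0$. Let $L_0$ be a large constant depending on $U$, and $L_2:=10^{-4}L_1$. The statement is trivial if $L_2\le L_0$. So let $L_0\le L\le L_2$, and set $M^*:=\sup_{L_0\le\Lambda\le L_1}M_\Lambda$. We call admissible a quantity which is $O(M_{L_1}+L^{-\gamma/2}M^*)$, with a constant independent of $L_0$.

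\step{1}{The multipliers.}
We use a Morawetz multiplier \cite{LS} in the rest frame, regularized inside a subsonic cone. With $r=|x|$, let
$$\ell(t):=\tfrac12\sqrt{64L^2+t^2},\qquad b(s):=\int_0^s(1-\sigma^2)_+^4\,d\sigma,\qquad q:=\frac{b(r/\ell)}r,\qquad g_0:=\frac{b'(r/\ell)}\ell .$$
Let $F_0:=qx$ and $F:=F_0-\chi_0(8r/\ell)F_0(a(t),t)$. We have $|a(t)|\le4\gc\ell$, so $F$ vanishes at the centre of the ring, and
\begin{equation}\label{eq:weights}
\jb y^{-1}|F|+|\nabla_{t,x}F|+q\le\frac C{\ell+r},\qquad|\nabla_{t,x}q|\le\frac C{(\ell+r)^2}.
\end{equation}
We apply Lemma \ref{lem:virial} to $F$ and $q$, both multiplied by $\chi_0(|(t,x)|/(20L_2))$. By \eqref{eq:weights}, \eqref{eq:force} and a dyadic decomposition in $\ell+r$, the term containing $\cF$ is admissible. So is the integral of $(\ell+r)^{-2}(e_0+\tilde e)$. The region where the cut-off is not constant contributes $O(M_{L_1})$ to all the other terms. Below, we integrate over the region where it equals $1$.

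\step{2}{The quadratic terms.}
Let $\nabla_{\rm ang}$ be the angular part of the gradient. For the pair $(F_0,q)$, the first term of $\cQ$ is $2g_0|\partial_r\Phi|^2+2q|\nabla_{\rm ang}\Phi|^2$, and
$$g=g_0\le q,\qquad-\Delta q=\frac{8(1-r^2/\ell^2)_+^3}{\ell^3}\ge\frac{8g_0}{\ell^2},\qquad\partial_tF_0=-\ell'g_0\frac x\ell,\qquad\partial_tq=-\frac{\ell'g_0}\ell .$$
We have $|\ell'|\le1/2$, $|\Delta g_0|\le C\ell^{-3}$ and $|\nabla_{\rm ang}\Phi|^2\ge\frac34|\nabla_{\rm ang}\eps|^2-3|w|^2|\nabla\varphi|^2$. The field $F-F_0$ is supported in $\{r\le\ell/4\}$, where its derivatives are $O(\gc g_0)$. By \eqref{eq:crude}, for $\gc$ below an absolute constant,
$$\cQ\ge\frac{g_0}8\Big(e_0+\frac{|\eps|^2}{\ell^2}\Big)+\frac q4|\nabla_{\rm ang}\eps|^2-6q|w|^2|\nabla\varphi|^2-A\delta g_0\tilde e-\frac{Ce_0}{(\ell+r)^2}.$$
By \eqref{eq:loc1}, we may replace $g_0\tilde e$ by $Ag_0e_0$ in the integral, up to an admissible error. Setting $\cM':=\cM+6|w|^2|\nabla\varphi|^2$, we obtain, for $\delta$ small,
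\begin{equation}\label{eq:Mor}
\mathcal I:=\iint g_0\Big(e_0+\frac{|\eps|^2}{\ell^2}\Big)+q|\nabla_{\rm ang}\eps|^2\le C\Big|\iint q\cM'\Big|+\text{admissible terms}.
\end{equation}

\step{3}{The cubic terms.}
We have $q\chi_0(4r/\ell)\le Cg_0$. By \eqref{eq:crude}, this part of $q$ contributes at most $A\delta\mathcal I$ and an admissible term. We split the rest of $q$ into smooth dyadic pieces $q_\Lambda$, supported in $\{\Lambda/2\le r\le2\Lambda,\ r\ge\ell/4\}$. The pieces with $\Lambda\ge L_2$ contribute $O(M_{L_1})$. On the support of the others, $|t|\le16\Lambda$, $|y|\sim\Lambda$ and $q\sim1/\Lambda$, and $\Lambda\ge L/2$.

Let $\lambda:=\Lambda^{99/100}$. The function $q_\Lambda$ differs by $O(\lambda\Lambda^{-2})$ from its convolution with $\lambda^{-4}\chi_1^3(\cdot/\lambda)$. This convolution is a superposition of functions $\chi^3$ as in Lemma \ref{lem:cubic}. For each centre $(t_*,x_*)$, we apply the lemma with the plane orthogonal to $x_*$. On the corresponding ball,
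$$|\nabla_\perp\eps|\le|\nabla_{\rm ang}\eps|+C\frac\lambda\Lambda|\nabla\eps|,\qquad\lambda^{-2}|\eps|^2\le C\frac{\Lambda^2}{\lambda^2}e .$$
Let $S_\Lambda$ be the union of the boxes involved. By \eqref{eq:loc1} and \eqref{eq:force}, $\iint_{S_\Lambda}|f|^2\lesssim M_{100\Lambda}$. Therefore
$$\Big|\iint q_\Lambda\cM'\Big|\lesssim\delta\iint_{S_\Lambda}q|\nabla_{\rm ang}\eps|^2+\Big(\frac\lambda\Lambda+\lambda^{-1/20}\frac{\Lambda^2}{\lambda^2}+\frac{\lambda^{1/2}}\Lambda\Big)M_{100\Lambda}.$$
The bracket is $O(\Lambda^{-1/100})$, and the sets $S_\Lambda$ have bounded overlap. We sum over $\Lambda$ and absorb the term $A\delta\mathcal I$ in \eqref{eq:Mor}. This shows that $\mathcal I$ is admissible.

\step{4}{End of the proof.}
By the Hardy inequality on the ball $\{|y|\le\ell/4\}\subset\{r\le\ell/2\}$,
\begin{equation}\label{eq:final}
\int_{|t|\le L_2}\frac{dt}{\ell}\int_{|y|\le\ell/4}e\le C\mathcal I\le AM_{L_1}+AL^{-\gamma/2}M^* .
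\end{equation}
Since $\ell/4\ge\max\{L,|t|/8\}$, the left-hand side is at least $M_L/5$. For $L_2\le L\le L_1$, we have $M_L\le10^4M_{L_1}$. Hence $M^*\le AM_{L_1}+AL_0^{-\gamma/2}M^*$, and $M^*\lesssim M_{L_1}$ once $L_0$ is fixed large enough. For $L\le L_0$, we have $M_L\le L_0M_{L_0}$. Finally, the part $|t|\le L_2$ of the integral in \eqref{eq:mono} is bounded by \eqref{eq:final} with $L=L_0$, and the other part is $O(M_{L_1})$.\qed

\subsection{Proof of Proposition \ref{prop:mom}}

The momentum is quadratic, so $P(\Psi)=\cP(t)+P(\Phi)$. Moreover $P(\Phi)=\frac12\int\bp$, because $\bp$ and $\im(\bar h\nabla h)$ differ by the gradient of a function in $W^{1,1}$. We apply Lemma \ref{lem:virial} with $q=0$ and
$$F:=\vartheta(t)\big(1-\chi_0(|y|/\varrho(t))\big)e_k,\qquad\vartheta:=\min\{s,1\}_+,\qquad\varrho:=1+s/32 .$$
Since $P(\Psi)$ is conserved, $\frac12\iint\vartheta'\bp_k$ is, up to sign, the $k$-th component of the difference in \eqref{eq:mom}. Apart from the term containing $\cF$, all the other terms are bounded by $\int_{t_0}^{t_1}\varrho^{-1}\int_{|y|\le2\varrho}\tilde e$. By \eqref{eq:loc1}, this is controlled by the right-hand side of \eqref{eq:mom}. The weight in front of $\cF$ is $O(1/(\varrho+|y|))$. We decompose dyadically in $\varrho+|y|$, and use \eqref{eq:force} at $t_0$ and at $t_1$.\qed

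\appendix
\section{On the core of the rings: Proof of Proposition \ref{prop:core}}

We drop the index $n$ and pass freely to subsequences. Let $R:=\sqrt\gp/\pi$ and $j:=\im(\bar U\nabla U)$. By \eqref{eq:Ep}, $E(U)\le(2\pi^2+o(1))R\ln R$ and $\gc=O(R^{-1}\ln R)$. We use the following known results.

\begin{itemize}
\item[(a)] $|U|^2\le1+\gc^2/4$, and all derivatives of $U$ are bounded uniformly in $n$ \cite{BGSa}.
\item[(b)] For each $\sigma>0$ there is $\eta>0$ such that, for any small fixed $r_0$ and large $n$, $|U(x)|\ge1-\sigma$ whenever the energy in $B(x,r_0R)$ is at most $\eta r_0R\ln R$. This is the $\eta$-ellipticity theorem of \cite{BOS}.
\item[(c)] On any ball, the fields $\frac1{2\pi}\curl\im(\bar u\nabla u)$, with $u=U(x_n+R\,\cdot)$, converge in the sense of distributions to an integral $1$-current without boundary in that ball. Its mass in an open set $O$ is at most the lower limit of $(\pi R\ln R)^{-1}$ times the energy of $U$ in $x_n+RO$ \cite{JSo,ABO}.
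\item[(d)] A solution of $\Delta u+u(1-|u|^2)=0$ on $\R^2$ with $0<\int(1-|u|^2)^2<8\pi$ is $V$ up to the symmetries of the equation, and this integral equals $2\pi$ \cite{BMR,Mi}.
\end{itemize}

\step{1}{Concentration on a circle.}
This step follows \cite{BOS}. By (b) and the axial symmetry, $S:=\{|U|\le1/2\}$ is contained in a bounded number of balls of radius $CR$ centred on the axis. We may assume that their mutual distances are much larger than $R$. Let $\tilde j:=\theta(|U|^2)j$, where $\theta$ is smooth and positive, with $\theta(s)=1/s$ for $s\ge1/4$. Then $|\tilde j-j|\le C|n_U||j|$, and $\curl\tilde j$ is supported in $S$. Near infinity, $\tilde j$ is the gradient of the phase, which differs from $\im U$ by $O(|x|^{-4})$. An integration by parts gives
$$\gp=\frac14\int(-x_2,x_1,0)\cdot\curl\tilde j+O(E(U)).$$
Since $\|\tilde j-j\|_{L^1}=o(R^2)$, the currents given by (c) around these balls have compact support, and $\frac12(x_1dx_2-x_2dx_1)$ has total integral $\pi$ on them. Their total mass is at most $2\pi$. By the isoperimetric inequality they reduce to one horizontal unit circle, which is centred on the axis by symmetry. By (c), this circle carries all the energy up to $o(R\ln R)$. By (a) and (b), after a translation, $|U|\to1$ uniformly outside a neighbourhood of size $o(R)$ of the circle of radius $R$ in $\{x_3=0\}$.

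\step{2}{There is a single vortex.}
In the meridian half-plane, the two-dimensional energy of $U$ at distance at most $R/2$ from this circle is at most $(\pi+o(1))\ln R$. In that region, $U$ solves the planar Ginzburg-Landau equation up to an error $O(R^{-1}\ln R)|\nabla U|$. For discs $D_\varrho$ centred near the circle, with $\varrho\le R^{3/4}$, the Pohozaev identity gives
$$\frac12\int_{D_\varrho}n_U^2\le\varrho\int_{\partial D_\varrho}\Big(\frac12|\nabla U|^2+\frac14n_U^2\Big)+o(1).$$
So the energy in $D_{\varrho_2}\setminus D_{\varrho_1}$ is at least $(\frac12\int_{D_{\varrho_1}}n_U^2-o(1))\ln(\varrho_2/\varrho_1)$. Take $\varrho_2=R^{3/4}$. We see that around any sequence of points where $n_U$ stays away from $0$, the limit of $U$ satisfies $\int(1-|u|^2)^2\le8\pi/3$. It is a vortex by (d). Such a sequence exists, since $S$ is not empty.

Suppose that two such sequences are at distance $D\to+\infty$. We use two disjoint annuli of outer radius $\min\{D/2,R^{3/4}\}$ and, if $2D<R^{3/4}$, an annulus of radii $2D$ and $R^{3/4}$ around both vortices. The energy is then at least $(3\pi/2-o(1))\ln R$, which is impossible. This proves the first assertion, with $R_n\sim R$. It also shows that $n_U$ and $\nabla U$ tend to $0$ as $\gd\to+\infty$, uniformly in $n$, because limits of modulus one are constant.

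\step{3}{Decay away from the core.}
From \eqref{TW},
$$\nabla\cdot\tilde j=\nabla\cdot\big(\tilde j-j+\tfrac12\gc\,n_Ue_3\big),\qquad(2-\Delta)n_U=2\gc j_3-2|\nabla U|^2-2n_U^2 .$$
The field $\curl\tilde j$ is bounded and supported in $\{\gd\le C\}$, so its Biot-Savart integral is bounded by $C\min\{\jb\gd^{-1},R\jb\gd^{-2}\}$. Let $\|\cdot\|$ be the norm of $L^{100}(\jb\gd^{90}dx)$. The last bound has norm $O(R^{1/100})$. The weight is in the Muckenhoupt class $A_{100}$ uniformly in $R$, because a ball of radius $\varrho$ meets $\{\gd\le t\}$ in a volume at most $C\varrho t^2$. Let $Y:=|\tilde j|+|n_U|+|\nabla n_U|$, which dominates $|\nabla U|$ outside the core. The weighted Calder\'on-Zygmund inequality gives
$$\|Y\|\le CR^{1/100}+C\|Y^2\|+C\gc\|Y\| .$$
These norms are finite by Theorem \ref{thm:known}. By Step 2, we can absorb the part of $Y^2$ where $\gd$ is large, and $\|Y\|^{100}\le CR$. Hence $\int_{B(x,1)}Y^{100}\le C\jb{\gd(x)}^{-89}$. Here we use the axial symmetry when $x$ is at distance at least $R/2$ from the axis, and $R\le C\gd(x)$ otherwise. As $Y$ is uniformly Lipschitz, $Y\le C\jb\gd^{-89/103}$. Interpolation with the bounds (a) gives \eqref{eq:tail}.\qed

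\section{Complements on the Hessian and orbital stability}

\subsection{Proof of Proposition \ref{prop:H}}

It suffices to consider a sequence as in Proposition \ref{prop:core}, and to prove the statement for $n$ large. We write $r=(x_1^2+x_2^2)^{1/2}$, $j=\im(\bar U\nabla U)$ and $P'(\phi):=\jb{-i\partial_3U,\phi}$.

\step{1}{Coercivity under local orthogonality conditions.}
Take a large fixed $d_0$, and functions $\chi_a$, $\chi_b$ of $\gd$ with $\chi_a^2+\chi_b^2=1$, $\chi_b=0$ for $\gd\le d_0$ and $\chi_b=1$ for $\gd\ge d_0+1$. Let $\psi:=\chi_b\phi/U$. The field $2j-\gc|U|^2e_3$ is divergence free, and
\begin{equation}\label{eq:IMS}
\begin{split}
H(\phi)={}&H(\chi_a\phi)-\int(|\nabla\chi_a|^2+|\nabla\chi_b|^2)|\phi|^2\\
&+\int|U|^2|\nabla\psi|^2+2|U|^4\psi_1^2+2\psi_1(2j-\gc|U|^2e_3)\cdot\nabla\psi_2,
\end{split}
\end{equation}
$$P'(\phi)=\jb{-i\partial_3U,\chi_a^2\phi}+\int\chi_bj_3\psi_1+\tfrac12n_U\partial_3(\chi_b\psi_2).$$
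These formulae extend $H$ and $P'$ to $X\oplus\R\,iU$. The function $iU$ is in the kernel of the bilinear form $H$, and $P'(iU)=0$. Let $\tilde X$ be the space of axisymmetric functions in $X\oplus\R\,iU$, with
$$\|\phi\|_*^2:=\|\phi\|^2_{H^1(\gd\le d_0+1)}+\int|\nabla\psi|^2+\psi_1^2 .$$
By \eqref{eq:tail}, the last integrand in \eqref{eq:IMS} is a positive definite form in $(\nabla\psi,\psi_1)$. Hence
\begin{equation}\label{eq:Gard}
H(\phi)\ge C^{-1}\|\phi\|_*^2-C\|\phi\|^2_{L^2(\gd\le d_0+1)},\qquad|P'(\phi)|\le CE(U)^{1/2}\|\phi\|_* .
\end{equation}
We claim that $H(\phi)\ge C^{-1}\|\phi\|_*^2$ if $\phi\in\tilde X$ is orthogonal to $r\partial_rU$, $\partial_3U$ and $iU$ in $L^2(\gd\le1)$. Otherwise, we normalize counterexamples by $\|\phi\|_*^2=R_n$, and take a weak limit $\phi$ in the meridian plane. It is non-zero by \eqref{eq:Gard}. It satisfies $H_V(\phi)\le0$, where $H_V$ is defined by the planar version of \eqref{eq:IMS}. Let $\alpha$ be the mean of $\im(\phi/V)$ on circles, and $\phi':=\phi-i\alpha V$. By the Poincar\'e inequality on circles, $\phi'$ lies in the space of \cite{DFK}, and $H_V(\phi)=H_V(\phi')+\int\rho^2|\nabla\alpha|^2$. Hence $\phi\in\Span(\partial_sV,\partial_zV,iV)$, which contradicts the orthogonality conditions.

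\step{2}{Axisymmetric perturbations.}
Let $\phi^0:=r\partial_rU$. By scaling in $(x_1,x_2)$, we have $P'(\phi^0)=-2\gp$ and $H(\phi^0,\phi)=2\sum_{k\le2}\jb{\partial_kU,\partial_k\phi}$. In particular $H(\phi^0)=0$. Outside the core, $\jb{\partial_kU,\partial_k\phi}_\C=|\partial_kU|^2\psi_1+\jb{\partial_kU,U\partial_k\psi}_\C$, so $|H(\phi^0,\phi)|\le CE(U)^{1/2}\|\phi\|_*$. Modulo $\partial_3U$ and $iU$, any $\phi\in\tilde X$ can be written as $t\phi^0+\phi^\perp$, with $\phi^\perp$ as in Step 1. If $P'(\phi)=0$, then $\gp|t|\le CE(U)^{1/2}\|\phi^\perp\|_*$, and
$$H(\phi)\ge\big(C^{-1}-CE(U)/\gp\big)\|\phi^\perp\|_*^2 .$$
By \eqref{eq:Ep}, $H$ is thus positive on the axisymmetric functions of $X\cap\ker P'$, except on $\R\,\partial_3U$. In particular, its Morse index on axisymmetric functions is at most one.

\step{3}{The other azimuthal modes.}
On functions $\phi\cos m\theta$ and $\phi\sin m\theta$, with $\phi$ axisymmetric and $m\ge1$, the form $H$ reduces to a multiple of $H_m(\phi):=H(\phi)+m^2\int|\phi|^2/r^2$. The function $\partial_rU$ is in the kernel of $H_1$, by translation invariance. In particular $H(\partial_rU)<0$. If $H_1(\phi)\le0$, then $H$ is negative definite on $\Span(\phi,\partial_rU)$, so $\phi\in\R\,\partial_rU$. Hence $H_1\ge0$ with a one-dimensional kernel, and $H_m>0$ for $m\ge2$. An axisymmetric element of $\ker\cH$ lies in $\ker P'$, since otherwise Step 2 would give $H(\partial_rU)\ge0$. This proves $(i)$.

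\step{4}{The family $U_c$.}
For $U_c=1+u$, equation \eqref{TW} reads
$$-\Delta u+ic\cdot\nabla u+2u_1=N(u):=-|u|^2-(2u_1+|u|^2)u .$$
Let $Y$ be the Banach space of $C^1$ functions satisfying \eqref{eq:decay}. The left-hand side has a fundamental solution $G_c$, with symbol
$$\frac1{|\xi|^4+2|\xi|^2-(c\cdot\xi)^2}\begin{pmatrix}|\xi|^2&ic\cdot\xi\\-ic\cdot\xi&2+|\xi|^2\end{pmatrix}.$$
Near the origin, $\nabla^kG_c=O(|x|^{-1-k})$. At infinity, the entry $(l,l')$ of $\nabla^kG_c$ is $O(|x|^{l+l'-5-k})$. The derivatives in $c$ obey the same bounds. Thus $G_c*S\in Y$, with smooth dependence on $c$, when $S_1=O(\jb x^{-7/2})$, $S_2=O(\jb x^{-9/2})$ and $\int S_2=0$. For $u\in Y$, the real and imaginary parts of $N(u)$ are $O(\jb x^{-4})$ and $O(\jb x^{-5})$.

Choose $\zeta_0,\dots,\zeta_3\in C_c^\infty$ dual to $iU,\partial_1U,\partial_2U,\partial_3U$, and a real $\zeta\in C_c^\infty$ of integral one. With $S:=N(u)+\sum\lambda_j\zeta_j$, consider the system for $(u,\lambda)\in Y\times\R^4$
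$$u=G_c*\Big(S-i\zeta\int S_2\Big),\qquad\int S_2=0,\qquad\jb{1+u-U,\zeta_j}=0\quad(1\le j\le3).$$
At $(U-1,0)$ and $c=\gc e_3$, its linearization is a compact perturbation of the identity. An element of its kernel satisfies $\cH u=\sum\lambda_j\zeta_j$. Testing with $iU$ and $\partial_jU$ gives $\lambda=0$, and then $u=0$ by $(i)$. So the implicit function theorem applies. Testing the resulting equation with $iU_c$ and $\partial_jU_c$ shows that $\lambda(c)=0$. This provides $U_c$ and \eqref{eq:decay}.

At $c=\gc e_3$ we have $\cH\partial_{c_j}U_c=-i\partial_jU$, so $\partial_{c_k}P_j(U_c)=H(\partial_{c_j}U_c,\partial_{c_k}U_c)$. Modulo $\ker\cH$, these three functions are non-zero and belong to the modes $\cos\theta$, $\sin\theta$ and $1$. So the matrix is diagonal, and its first two entries are positive by Step 3. If the last one vanished, we would have $P'(\partial_{c_3}U_c)=H(\partial_{c_3}U_c)=0$, which contradicts $(i)$.\qed

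\subsection{Proof of Proposition \ref{prop:modul}}

\begin{lemma}\label{lem:chart}
The map $\Gamma$ is a homeomorphism between neighbourhoods of $0\in X$ and $1\in\cX$, and $d(\Gamma(\eps),1)$ is comparable to $\|\eps\|_X$. It identifies $C^1$ curves in $H^\infty$ with $C^1$ curves in $1+H^\infty$. The set $1+H^\infty$ is dense in a neighbourhood of $U$ in $\cX$.
\end{lemma}

\begin{proof}
The continuity of $\Gamma$ and the bound $d(\Gamma(\eps),1)\le C\|\eps\|_X$ are clear. Given $\Phi=1+h$, the relations \eqref{eq:chart} amount to
$$\varphi=K\big(\varphi-\sin\varphi+\im(e^{-i\varphi}h)\big),\qquad w=e^{-i\varphi}\Phi-1 .$$
For $h$ small in $\dot H^1$, the first equation defines a contraction on a small ball of $\dot H^1\cap L^\infty$. It also contracts the $L^2$ distance when $h\in L^2$. This gives a unique small $\varphi$, with $C^1$ dependence on $h$, and $\|\nabla\eps\|_{L^2}\le C\|\nabla h\|_{L^2}$. Next, $w_2=(1-K)\eps_2\in H^1$. Since $w_1(2+w_1)=|\Phi|^2-1-w_2^2$ and $|w_1|\le|w_1(2+w_1)|+|w_1|^3$, we get $\|w_1\|_{L^2}\le C\,d(\Phi,1)$. The identity $2w_1=|\Phi|^2-1-|w|^2$ gives the continuity of $\Gamma^{-1}$. For the last assertion, note that $U-1\in H^\infty$, that $\Psi\mapsto\Psi-U+1$ is a bi-Lipschitz bijection of $\cX$, and that $C_c^\infty$ is dense in $X$.
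\end{proof}

The rest is the classical argument of \cite{GSS}, and by density we may assume that $\Psi^0\in1+H^\infty$. As long as $\Psi(t)$ is close to a translate of $U$, the implicit function theorem provides a translation after which $\Psi=U+h$, with $1+h=\Phi=\Gamma(\eps)$ and $\jb{h,Z_j}=0$ for $j\le3$. Let $\mathcal S:=E-\gc P_3$. By \eqref{TW},
\begin{align*}
\mathcal S(\Psi)-\mathcal S(U)&=\frac12\int\big(|\nabla h|^2+n_U|h|^2\big)+\frac14\int\big(|\Phi|^2-1+2\jb{U-1,h}_\C\big)^2-\gc P_3(\Phi)\\
&=\tfrac12H(\eps)+O(\|\eps\|_X^3).
\end{align*}
Here we have used $\|\nabla(h-\eps)\|_{L^2}\lesssim\|\eps\|_X^2$ and $P(\Phi)=\frac12\int\bp$. Similarly, $P_3(\Psi)-\gp=P'(\eps)+O(\|\eps\|_X^2)$ and $\jb{\eps,Z_j}=O(\|\eps\|_X^2)$ for $j\le3$. By \eqref{eq:decay}, $H$ is a compact perturbation of a coercive form on $X$. So Proposition \ref{prop:H} gives
$$\|\eps\|_X^2\lesssim H(\eps)+AP'(\eps)^2+A\sum_{j\le3}\jb{\eps,Z_j}^2\lesssim|\mathcal S(\Psi)-\mathcal S(U)|+|P_3(\Psi)-\gp|^2+\|\eps\|_X^3 .$$
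By conservation of $E$ and $P$, and a continuity argument, $\Psi(t)$ remains for all time within distance $A\,d(\Psi^0,U)$ of a translate of $U$. The implicit function theorem, applied now to the six conditions in \eqref{eq:decomp}, gives $a$ and $c$ and the bound \eqref{eq:orb}. These functions are of class $C^1$, because $\Psi\in C^1(\R,H^{-1}_{\rm loc})$. Finally, we test the equation \eqref{eq:h} for $h$ with the functions $Z_j$. Its only error term containing a derivative is $(a'-\gc e_3)\cdot\nabla h$, which we integrate by parts. This gives a linear system for $(a'-c,-c')$ whose matrix is close to the identity. Its right-hand side is bounded by the $L^2$ norm of $h$ on the supports of the $Z_j$, and \eqref{eq:beta} follows.\qed

\end{document}
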